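\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\g{{\bf g}}
\def\gb{\overline{\bf g}}
\def\gt{\widetilde{\bf g}}
\def\D{{\bf D}}
\def\R{{\bf R}}
\def\T{{\bf T}}
\def\K{{\bf K}}
\def\Z{{\bf Z}}
\def\HH{{\mathcal H}}
\def\NN{{\mathcal N}}
\def\LL{{\mathcal L}}
\def\TT{{\mathcal T}}
\def\RR{{\mathbb R}}
\def\Sp{{\mathbb S}}
\def\pr{\partial}
\def\la{\lambda}
\def\La{\Lambda}
\def\de{\delta}
\def\ep{\epsilon}
\def\si{\sigma}
\def\ga{\gamma}
\def\Ga{\Gamma}
\def\Om{\Omega}
\def\nab{\nabla}
\def\dk{\mathfrak{d}}
\def\les{\lesssim}

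\begin{document}

\title{Convergence to Kerr for vacuum black holes of bounded geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the late time behavior of a vacuum black hole which is not assumed to be close to Kerr. We assume a priori that its exterior has bounded geometry, that its horizon is red-shifted, that light crosses bounded regions in bounded time, and that its far field approaches that of a mass at rest. We show that its late time limits have a Hawking Killing field near the horizon and, along a set of times of density one, are stationary near infinity. If the black hole is asymptotically axisymmetric, each limit along this set either is a fixed subextremal Kerr exterior or contains two disjoint photon spheres. Within this class, a second photon sphere is thus the only obstruction to convergence to Kerr along these times. Neither smallness nor analyticity is assumed.
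\end{abstract}

\tableofcontents

\section{Introduction}

This paper is concerned with the mechanism by which a black hole solution of the Einstein vacuum equations
\begin{equation}\label{EVE}
\operatorname{Ric}(\g)=0
\end{equation}
relaxes to a Kerr solution. For small perturbations of Kerr the mechanism is the decay of solutions of the Teukolsky equation, whose nonlinear form was analyzed by Giorgi, Klainerman and Szeftel in \cite{GKS20}. Their formalism led to the nonlinear stability of slowly rotating Kerr \cite{KS,GKS22}; see \cite{DHRT} for Schwarzschild. The full range $|a|<m$ has recently been treated by Hintz \cite{Hintz} and by Szeftel \cite{Szeftel}. In all these works the solution starts close to Kerr. Here we prove a convergence theorem in which closeness to Kerr is replaced by a priori bounds of arbitrary size.

\subsection{General comments on the final state problem}

The stability of Kerr is the local part of a broader expectation, namely that an isolated vacuum black hole settles down to Kerr however it was formed. A proof of this would need three ingredients.
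\begin{enumerate}
\item Bounds on the geometry of the exterior which are uniform in time.
\item A proof that a solution obeying such bounds becomes stationary.
\item A classification of the stationary solutions.
\end{enumerate}
The first item contains weak cosmic censorship and is open. The third is the black hole uniqueness problem. It was solved in axial symmetry by Carter \cite{Carter} and Robinson \cite{Robinson}, and for analytic metrics with the help of Hawking's rigidity theorem, see \cite{CC,CCH}. For smooth metrics without axial symmetry see \cite{AIK1,AIK2} and the recent preprints \cite{HLLZ,Ext}.

We address the second item. As in soliton resolution for bounded solutions of semilinear wave equations \cite{DJKM}, we take the bounds for granted and classify the late time limits.

\subsection{Time-periodic and non-radiating solutions}

The usual argument for item 2 is that only a finite amount of radiation can reach infinity or cross the horizon. A late time limit therefore does not radiate, and one expects it to be stationary. This last step is not known even for time-periodic solutions.

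Near infinity, stationarity of periodic solutions was proved by Bi\v{c}\'ak, Scholtz and Tod \cite{BST} in the analytic class and by Alexakis and Schlue \cite{AS} in the smooth class. Dafermos \cite{Dafermos} treated spherically symmetric black holes with matter, starting from the horizon. Killing fields near compact, bifurcate or stationary horizons were constructed by Moncrief and Isenberg \cite{MI}, by Alexakis, Ionescu and Klainerman \cite{AIK1}, and by Petersen \cite{Petersen}. Ionescu and Klainerman \cite{IK} showed that Killing fields extend across null convex hypersurfaces.

As pointed out in \cite{AS}, the difficulty in reaching the whole exterior comes from trapped null geodesics, and a black hole always has some. We show that in axial symmetry a single photon sphere is harmless.

\subsection{Short summary of the setting}

\subsubsection{Assumptions}

Let $E=\{x\in\RR^3:\ r=|x|\geq1\}$. Let $\g$ be a solution of \eqref{EVE} on $[0,\infty)_t\times E$, smooth up to the boundary $\HH=\{r=1\}$. We call a tensor \emph{bounded} if its components in the coordinates $(t,x)$ are bounded, and so is each of their derivatives. Norms $|\cdot|$ are Euclidean unless indicated otherwise. A \emph{shell} is a region $\{r_1\leq r\leq r_2\}$ with $1<r_1<r_2$. The letters $c,C$ denote positive constants, on whose size we make no assumption.

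\begin{itemize}
\item[(A1)] \emph{Bounded geometry.} The tensors $\g$ and $\g^{-1}$ are bounded, $\g^{-1}(dt,dt)\leq-c$, and $(\g_{ij})\geq c\,(\de_{ij})$. Time is oriented by $t$.

\item[(A2)] \emph{Red-shifted horizon.} The hypersurface $\HH$ is null, and $dr\leq0$ on future causal vectors at $\HH$. Let $L$ be the generator with $Lt=1$, and write $\D_LL=\kappa L$. Along every generator,
\[
\int_{t_1}^{t_2}\kappa\,dt\geq c\,(t_2-t_1)-C,\qquad t_1\leq t_2.
\]

\item[(A3)] \emph{Uniform communication.} For every shell there is $T_0$ such that $q\in J^+(p)$ whenever $p,q$ lie in the shell and $T_0\leq t(p)\leq t(q)-T_0$.

\item[(A4)] \emph{Far field.} There are $m>0$ and $\de\in(0,1)$ such that, for $r$ large and all multi-indices $\alpha$,
\[
\limsup_{t\to\infty}|\pr_{t,x}^\alpha(\g-\g_m)(t,x)|\leq C_\alpha\, r^{-1-\de-|\alpha|},
\]
where $\g_m$ is the Schwarzschild metric of mass $m$ with area radius $r$.

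\item[(A5)] \emph{Asymptotic axial symmetry.} With $\Z=x^1\pr_2-x^2\pr_1$, the Lie derivative of $\g$ along $\Z$ tends to zero as $t\to\infty$, locally uniformly in $x$.
\end{itemize}
Assumption (A3) is a uniform way of saying that $\{r>1\}$ is the domain of outer communications. Assumption (A4) concerns fixed $x$, so it does not forbid radiation at null infinity.

\subsubsection{Late time limits}

Let $\g_s(t,x)=\g(t+s,x)$. By (A1), every sequence $s_n\to\infty$ has a subsequence along which $\g_{s_n}$ converges in $C^\infty_{loc}$ to a vacuum metric on $\RR\times E$. We call such a metric a \emph{limit} and denote the set of limits by $\Om$. This set is compact and invariant under time translations. Each limit satisfies (A1)--(A3) for all $t\in\RR$, and (A4) without the $\limsup$. Under (A5), $\Z$ is a Killing field of each limit.

\subsubsection{Photon spheres}

\begin{definition}
Consider a limit for which $\Z$ is Killing. A null geodesic is \emph{polar} if it is orthogonal to $\Z$. A \emph{tube} is a closed, embedded, $\Z$-invariant timelike hypersurface, diffeomorphic to $\RR\times\Sp^2$, which lies in a shell and separates $\HH$ from infinity. A \emph{photon sphere} is a tube which contains every polar null geodesic tangent to it.
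\end{definition}

In Kerr, in Boyer--Lindquist coordinates, a polar null geodesic which stays in a shell lies at the unique maximum of $(r^2-2mr+a^2)/(r^2+a^2)^2$. Thus every Kerr exterior with $|a|<m$ has exactly one photon sphere in this sense.

\subsection{Statement of the main theorems}

Our first result requires no symmetry.

\begin{theorem}[Stationarity near the two ends]\label{thm1}
Assume (A1), (A2) and (A4).
\begin{enumerate}
\item The area of the sections of $\HH$ converges to a number $A_\infty$. Every limit has a Killing field $\K$ on a region $\{1\leq r<1+\ep\}$, for which $\HH$ is a non-degenerate Killing horizon.
\item There is a set $\TT\subset[0,\infty)$ of density one such that every limit taken along a sequence in $\TT$ has a timelike Killing field $\T=\pr_t+O(r^{-1-\de})$ on a region $\{r>R\}$.
\end{enumerate}
\end{theorem}

The main result of the paper is the following dichotomy.

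\begin{theorem}[Kerr or two photon spheres]\label{thm2}
Assume (A1)--(A5). For every limit taken along a sequence in $\TT$, exactly one of the following holds.
\begin{itemize}
\item[(a)] The region $\{r>1\}$ is isometric to the exterior of $Kerr(a,m)$, where $|a|<m$ is determined by
\[
A_\infty=8\pi m\big(m+\sqrt{m^2-a^2}\big).
\]
\item[(b)] There are two disjoint photon spheres $S^-$ and $S^+$. The Killing field $\K$ extends to the region between $\HH$ and $S^-$, and $\T$ extends to the region outside $S^+$.
\end{itemize}
\end{theorem}

Alternative (b) is excluded by the following condition on the original spacetime. It says that long-lived light rays cross the axis at a single place.
\begin{itemize}
\item[(A6)] For every shell and every $\eta>0$ there is $T_0$ with the following property. If two null geodesics meet the positive $x^3$-axis at the same time $t\geq T_0$ and stay in the shell during $[t-T_0,t+T_0]$, then they meet it at points at most $\eta$ apart.
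\end{itemize}

\begin{corollary}[Convergence to Kerr]\label{cor1}
Assume (A1)--(A6). Then every limit along $\TT$ is the exterior of $Kerr(a,m)$. Moreover every limit, along any sequence of times, is isometric to $Kerr(a,m)$ near the horizon.
\end{corollary}

\begin{corollary}[Periodic black holes]\label{cor2}
Let $\g$ be axisymmetric and periodic in $t$, and let it satisfy (A1)--(A4). If $\g$ does not have two disjoint photon spheres, it is a subextremal Kerr exterior.
\end{corollary}

\begin{remark}
Suppose that $\g$ satisfies (A1), that $\HH$ is null, and that $\g_s$ converges to a subextremal Kerr metric, written in coordinates adapted to its symmetries which are regular at the horizon and of Boyer--Lindquist type for large $r$. Then (A2)--(A6) hold. In this sense these assumptions are necessary for the conclusion.
\end{remark}

\begin{remark}
The results fall short of the final state conjecture in four ways. Conditions (A1)--(A4) are assumed, not derived from initial data. Theorem \ref{thm2} needs asymptotic axial symmetry. Away from the horizon we do not control a set of times of density zero. Finally, we do not know whether (b) can occur in vacuum.

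Alternative (b) would describe a shell of radiation held by its own gravity, that is, a geon in the sense of Wheeler \cite{Wheeler} surrounding the black hole. Static shells of this kind exist for massless Vlasov matter \cite{Andreasson}, which models gravitational waves of high frequency \cite{Burnett}. This suggests that (b) cannot be excluded by an argument which is stable under high frequency limits.
\end{remark}

\subsection{Main ideas of the proof}

Theorem \ref{thm1} follows the scheme of \cite{MI,Petersen} and \cite{BST,AS}. One shows that a candidate vectorfield is Killing to infinite order and then applies a Carleman estimate. We have neither periodicity nor an expansion at null infinity. At the horizon, boundedness for all $t\in\RR$ takes the place of periodicity. At infinity we average over a translation invariant measure on $\Om$, which makes $\pr_t$ skew-adjoint.

The main step is to extend the two Killing fields into the strong field region, where no convex foliation is given. We construct the foliation together with the Killing field. Where the field is known, polar null geodesics project to geodesics of a two dimensional optical metric. We move the boundary of the known region by the curve shortening flow of this metric. The flow preserves convexity, and convexity lets us extend the Killing field, and with it the metric which drives the flow. Curve shortening was used to build convex foliations of a given surface in \cite{BGL}. Here the surface is not known in advance and might degenerate, and we use (A3) to show that it does not.

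The two flows, one from the horizon and one from infinity, converge to photon spheres. If these meet, the two Killing fields match and the Carter--Robinson theorem applies.

\subsection{Structure of the paper}

\begin{itemize}
\item Section \ref{sec:formalism} contains the equations for approximate Killing fields and the extension across a convex tube.
\item In sections \ref{sec:horizon} and \ref{sec:infinity} we construct $\K$ and $\T$.
\item In section \ref{sec:sweep} we extend them up to photon spheres.
\item In section \ref{sec:proofs} we prove Theorem \ref{thm2} and its corollaries.
\end{itemize}

\section{A formalism for approximate Killing fields}\label{sec:formalism}

In this section $\g$ is a limit, $\D$ is its connection and $\R(U,V)=[\D_U,\D_V]-\D_{[U,V]}$. The use of a coupled wave-transport system is due to \cite{AIK1,IK}. We give a version based on Killing transport which serves all three of our applications.

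\subsection{Main equations}

Let $X$ be a vectorfield and $\La$ a field of skew-adjoint endomorphisms. Let $\La$ act on tensors as a derivation, and set $\LL=\D_X+\La$. Then $\LL\g=0$. Define
\[
P(U)=\D_UX+\La U,\qquad Q(U)=\D_U\La-\R(X,U),\qquad W=\LL\R .
\]
If $P=0$ then $X$ is Killing. Conversely, if $X$ is Killing and $\La=-\D X$, then $P$, $Q$ and $W$ vanish.

\begin{remark}\label{rem:transport}
For a Killing field, $P=Q=0$ is a linear ODE for $(X,\D X)$ along any curve. By (A1), $|X|+|\D X|$ changes by at most a factor $Ce^{C\ell}$ along a curve of Euclidean length $\ell$. The same equations express all higher derivatives of $X$ in terms of $(X,\D X)$.
\end{remark}

\begin{lemma}\label{lem:equations}
For every tensor $S$,
\begin{equation}\label{comm}
\big(\D(\LL S)-\LL(\D S)\big)(U)=\D_{P(U)}S+Q(U)\cdot S .
\end{equation}
Moreover, with $*$ denoting linear combinations of contractions,
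\begin{align}
(\D_UP)(V)-(\D_VP)(U)&=Q(U)V-Q(V)U,\label{dP}\\
(\D_UQ)(V)-(\D_VQ)(U)&=-W(U,V)-\R(P(U),V)-\R(U,P(V)),\label{dQ}\\
\square W&=\R*W+\D^2\R*P+\D\R*\D P+\D\R*Q+\R*\D Q.\label{boxW}
\end{align}
\end{lemma}

\begin{proof}
The left side of \eqref{comm} equals
\[
\D_U(\LL S)-\LL(\D_US)+\D_{\LL U}S=\big(\R(U,X)+\D_U\La\big)\cdot S+\D_{[U,X]+\D_XU+\La U}S,
\]
which is the right side. The left side of \eqref{dP} is $\R(U,V)X+(\D_U\La)V-(\D_V\La)U$, and \eqref{dP} follows from the first Bianchi identity. By the second Bianchi identity, the left side of \eqref{dQ} is
\[
[\R(U,V),\La]-(\D_X\R)(U,V)-\R(\D_UX,V)-\R(U,\D_VX).
\]
Substituting $\D_UX=P(U)-\La U$ gives \eqref{dQ}. To obtain \eqref{boxW}, apply $\LL$ to the vacuum identity $\square\R=\R*\R$ and use \eqref{comm} twice.
\end{proof}

Suppose that for some vectorfield $N$ we have
\begin{equation}\label{gauge}
P(N)=0,\qquad Q(N)=0.
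\end{equation}
Then $(\D_VP)(N)=-P(\D_VN)$, and likewise for $Q$. Hence \eqref{dP} and \eqref{dQ} with $U=N$ are transport equations. Let $u$ denote the Cartesian components of $W$, and $w$ those of $(P,Q,\D P,\D Q)$. If $N$ is bounded, these equations, their first derivatives and \eqref{boxW} give
\begin{equation}\label{system}
|\square_\g u|+|Nw|\les|u|+|\pr u|+|w| .
\end{equation}

\subsection{A Carleman inequality}

All our Carleman estimates come from the following standard computation.

\begin{lemma}\label{lem:carleman}
Let $\ga$ be a Lorentzian metric with connection $\nab$ and wave operator $\square$. Let $\phi,b$ be smooth functions, let $u$ be compactly supported, and set $f=e^{\la\phi}u$. Then
\begin{equation}\label{carleman}
\begin{split}
\|e^{\la\phi}\square u\|^2\geq{}&\la^2\|2\nab\phi\cdot\nab f+f\square\phi\|^2+4\la\int(\nab^2\phi-b\ga)(\nab f,\nab f)\\
&+\int\Big(4\la^3(\nab^2\phi+b\ga)(\nab\phi,\nab\phi)-4\la^2b^2+2\la\square b-\la\square\square\phi\Big)f^2 .
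\end{split}
\end{equation}
If $N\phi\geq c$ and $|\operatorname{div}N|\leq C$, then for $\la$ large and $w$ compactly supported,
\begin{equation}\label{carlemanN}
\la\|e^{\la\phi}w\|\les\|e^{\la\phi}Nw\| .
\end{equation}
\end{lemma}

\begin{proof}
We have $e^{\la\phi}\square u=Af+Bf$, where $A=\square+\la^2\nab\phi\cdot\nab\phi$ and $B=-\la(2\nab\phi\cdot\nab+\square\phi)$. Integration by parts gives
\begin{align*}
2\langle Af,Bf\rangle&=\int4\la\nab^2\phi(\nab f,\nab f)+\big(4\la^3\nab^2\phi(\nab\phi,\nab\phi)-\la\square\square\phi\big)f^2,\\
\langle Af,bf\rangle&=\int-b\,\nab f\cdot\nab f+\big(\la^2b\,\nab\phi\cdot\nab\phi+\tfrac12\square b\big)f^2 .
\end{align*}
Since $\|Af\|^2\geq4\la\langle Af,bf\rangle-4\la^2\|bf\|^2$, we obtain \eqref{carleman}. Estimate \eqref{carlemanN} follows from $\int e^{2\la\phi}wNw=-\int(\la N\phi+\frac12\operatorname{div}N)e^{2\la\phi}w^2$.
\end{proof}

\subsection{Extension across a convex tube}

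The next result is a uniform version of the conditional extension theorems in \cite{AIK2,IK}.

\begin{proposition}\label{prop:extension}
Assume that $\Z$ is Killing. Let $S=\{\psi=0\}$ be a tube, where $\psi$ is $\Z$-invariant and bounded on a neighborhood of $S$ of uniform size. Assume that on $S$ we have $\g^{-1}(d\psi,d\psi)\geq c$ and
\begin{equation}\label{convex}
\D^2\psi(Y,Y)\geq c|Y|^2\qquad\text{whenever}\quad\g(Y,Y)=Y\psi=\g(Y,\Z)=0 .
\end{equation}
Then a Killing field $X$ on $\{0<\psi<\ep\}$ which commutes with $\Z$ extends, with the same properties, to $\{-\ep'<\psi<\ep\}$ for some $\ep'>0$.
\end{proposition}

\begin{proof}
Let $N$ be the gradient of $\psi$, and extend $(X,\La)=(X,-\D X)$ by solving \eqref{gauge}. The tensors $P,Q,W$ are $\Z$-invariant, vanish for $\psi\geq0$, and satisfy \eqref{system}.

We claim that at each $p\in S$ there is a number $b$ such that
\begin{equation}\label{finsler}
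|b|\leq C,\qquad\D^2\psi-b\g+C\,(d\psi\otimes d\psi+\Z\otimes\Z)\geq c\,|\cdot|^2,
\end{equation}
with constants independent of $p$. This is an open condition. By compactness it suffices to check it at each point of each limit of time translates of $(\g,\psi)$.

Condition \eqref{convex} passes to such limits away from the axis. At a point of the axis it holds, by continuity, for one tangent null direction, and hence for all of them by rotational symmetry. The subspace $\ker d\psi\cap\Z^\perp$ is Lorentzian. By Finsler's lemma, $\D^2\psi-b\g$ is positive definite on it for some $b$. This gives \eqref{finsler}.

Let $\varpi^2=(x^1)^2+(x^2)^2$ and define the $\Z$-invariant functions
\[
d_p=(t-t_p)^2+(x^3-x^3_p)^2+(\varpi^2-\varpi_p^2)^2,\qquad\phi=\psi+C_1\psi^2-\ep_1d_p .
\]
Choose $C_1$ large, then $\ep_1$ and $\eta$ small, all independent of $p$. On $\{d_p<\eta\}$ we then have
\[
\D^2\phi-b\g+C\,\Z\otimes\Z\geq\tfrac c2|\cdot|^2,\qquad(\D^2\phi+b\g)(\D\phi,\D\phi)\geq1,\qquad N\phi\geq\tfrac c2 .
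\]
The components of a $\Z$-invariant tensor satisfy $|\Z u|\les|u|$. For such tensors supported in $\{d_p<\eta\}$, Lemma \ref{lem:carleman} therefore gives, for large $\la$,
\begin{equation}\label{carlemanfull}
\la^3\|e^{\la\phi}u\|^2+\la\|e^{\la\phi}\pr u\|^2+\la^2\|e^{\la\phi}w\|^2\les\|e^{\la\phi}\square u\|^2+\|e^{\la\phi}Nw\|^2 .
\end{equation}
Apply this to $\chi(d_p)(u,w)$, where $\chi$ is a cutoff equal to $1$ on $[0,\eta/2]$. The right side of \eqref{system} is absorbed. The terms with derivatives of $\chi$ are supported in $\{\psi\leq0,\ d_p\geq\eta/2\}$, where $\phi\leq-\ep_1\eta/2$. Letting $\la\to\infty$, we find $P=0$ on a ball around $p$ whose radius does not depend on $p$.
\end{proof}

\section{The Hawking field near the horizon}\label{sec:horizon}

\subsection{Geometry of the limiting horizon}

\begin{lemma}\label{lem:area}
The area of the sections of $\HH$ converges as $t\to\infty$. In every limit, the null second fundamental form of $\HH$ vanishes.
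\end{lemma}

\begin{proof}
The Raychaudhuri equation for the original metric reads
\[
L(\operatorname{tr}\chi)=\kappa\operatorname{tr}\chi-\tfrac12(\operatorname{tr}\chi)^2-|\hat\chi|^2 .
\]
If $\operatorname{tr}\chi$ were negative somewhere, it would tend to $-\infty$ along that generator by (A2), contradicting (A1). So the area is nondecreasing, and it is bounded by (A1). In a limit the area is constant and $\operatorname{tr}\chi\geq0$. Hence $\operatorname{tr}\chi=0$, and then $\hat\chi=0$.
\end{proof}

For the rest of the section we fix a limit $\g$.

\begin{lemma}\label{lem:gaussian}
On a neighborhood of $\HH$ of uniform size there are coordinates $(v,\rho,y)\in\RR\times[0,\rho_0]\times\Sp^2$ in which
\begin{equation}\label{gaussian}
\g=2\,dv\,d\rho-F\,dv^2+2h_A\,dy^Adv+\ga_{AB}\,dy^Ady^B .
\end{equation}
The change of coordinates and its inverse have bounded derivatives of all positive orders. On $\HH=\{\rho=0\}$ we have $F=h=0$ and $\pr_\rho F=2$, and both $\ga$ and $\pr_\rho h$ are independent of $v$.
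\end{lemma}

\begin{proof}
Let $y$ label the generators. By Lemma \ref{lem:area}, the flow of $L$ maps the $t$-sections isometrically onto each other. Its derivatives are therefore bounded uniformly in time. In the coordinates $(t,y)$ set
\[
f(t,y)=\int_{-\infty}^t\exp\Big(-\int_s^t\kappa(s',y)\,ds'\Big)ds .
\]
By (A1) and (A2), $f$ is bounded and $f\geq c$. Since $Lf+\kappa f=1$, the field $\K=fL$ satisfies $\D_\K\K=\K$.

By Lemma \ref{lem:area} there is a bounded $1$-form $\zeta$ on $\HH$ such that $\D_Y\K=\zeta(Y)\K$ for $Y$ tangent to $\HH$. Then $\R(Y,Y')\K=d\zeta(Y,Y')\K$. Taking a trace gives $d\zeta(\K,Y)=\operatorname{Ric}(\K,Y)=0$. Thus $d\zeta$ is pulled back from $\Sp^2$, where it has zero integral. We may therefore write $\zeta=dv+\beta$, with $\beta$ a fixed $1$-form on $\Sp^2$. The form $dv$ is bounded and $\K v=1$.

Let $N$ be the null normal to the $v$-sections with $\g(N,\K)=1$. Let $\rho$ be the affine parameter of the geodesics it generates, and keep $(v,y)$ constant along them. This gives \eqref{gaussian}. On $\HH$ we have $\frac12\pr_\rho F=\zeta(\K)=1$ and $-\frac12\pr_\rho h_A=\zeta(\pr_A)=\beta_A$.
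\end{proof}

If $\Z$ is Killing we take $\beta$ to be $\Z$-invariant. Then so are $v$ and $\rho$.

\subsection{Stationarity to infinite order}

The following induction is that of \cite{MI}, with boundedness in place of periodicity.

\begin{lemma}\label{lem:jets}
The tensor $\pr_v\g$ and all its derivatives are $O(\rho^k)$ for every $k$, uniformly in $v$.
\end{lemma}

\begin{proof}
By Taylor's formula it suffices to prove the following for all $k\geq0$: on $\HH$, the quantities $\pr_\rho^j\ga$ for $j\leq k$, and $\pr_\rho^jF$, $\pr_\rho^jh$ for $j\leq k+1$, do not depend on $v$. The case $k=0$ is Lemma \ref{lem:gaussian}. Assume the statement for some $k$.

The Ricci components of \eqref{gaussian} are sums of monomials in $F,h,\ga,\ga^{-1}$, each carrying two derivatives in total. The form \eqref{gaussian} is invariant under $(v,\rho)\mapsto(v/c,c\rho)$. So the components are homogeneous if we give $\pr_\rho,\pr_v,h,F$ the weights $-1,1,1,2$.

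The components $\operatorname{Ric}_{AB}$ and $\operatorname{Ric}_{\rho v}$ have weight $0$. Their monomials are therefore of four types:
\begin{itemize}
\item derivatives $\pr_A,\pr_B$, and no factor $F$ or $h$;
\item derivatives $\pr_v,\pr_\rho$, and no factor $F$ or $h$;
\item derivatives $\pr_A,\pr_\rho$, and one factor $h$;
\item derivatives $\pr_\rho,\pr_\rho$, and one factor $F$ or two factors $h$.
\end{itemize}
The component $\operatorname{Ric}_{\rho A}$ has weight $-1$. Its monomials have either $\pr_A,\pr_\rho$ and no factor $F$ or $h$, or $\pr_\rho,\pr_\rho$ and one factor $h$.

Apply $\pr_\rho^k$ and set $\rho=0$. A term survives only if each factor $F$ or $h$ carries a $\rho$-derivative. By the induction hypothesis, a $v$-derivative must fall on $\pr_\rho^{k+1}\ga$. So the terms of $\pr_\rho^k\operatorname{Ric}_{AB}$ not covered by the hypothesis are multiples of $\pr_v\pr_\rho^{k+1}\ga$, $\pr_\rho F\,\pr_\rho^{k+1}\ga$ and $\pr_\rho^{k+2}F$, with coefficients depending only on $\ga$. These coefficients can be read off from the case $h=0$, $F=F(\rho)$, $\ga=\ga(v,\rho)$, in which
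\[
\operatorname{Ric}_{AB}=-\pr_v\pr_\rho\ga_{AB}-\tfrac12\pr_\rho(F\pr_\rho\ga_{AB})+\text{terms quadratic in }\pr\ga .
\]
Since $\pr_\rho F=2$ on $\HH$, we conclude that $(\pr_v+k+1)\pr_\rho^{k+1}\ga$ does not depend on $v$. As $\pr_\rho^{k+1}\ga$ is bounded for $v\in\RR$, it does not depend on $v$ either.

By the same count we now have, on $\HH$,
\[
\pr_\rho^k\operatorname{Ric}_{\rho A}=\tfrac12\pr_\rho^{k+2}h_A+\ldots,\qquad\pr_\rho^k\operatorname{Ric}_{\rho v}=-\tfrac12\pr_\rho^{k+2}F+\ldots,
\]
where the omitted terms do not depend on $v$. This closes the induction.
\end{proof}

\subsection{Unique continuation from the horizon}

\begin{proposition}\label{prop:horizon}
For some $\rho_1>0$, the field $\K=\pr_v$ is Killing on $\{\rho\leq2\rho_1\}$. In $\{0<\rho\leq2\rho_1\}$, both $\K$ and the level sets of $\rho$ are timelike, and $\D^2\rho(Y,Y)<0$ for all null $Y\neq0$ tangent to these level sets.
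\end{proposition}

\begin{proof}
Take $X=\pr_v$ and $N=\pr_\rho$. By Lemma \ref{lem:jets}, $\D X$ is skew on $\HH$. Define $\La$ by $Q(N)=0$, with $\La=-\D X$ on $\HH$. Since $X$ is a Jacobi field along the geodesics tangent to $N$, we have $\D_N(P(N))=0$. So \eqref{gauge} holds. By Lemma \ref{lem:jets}, the pair $(X,-\D X)$ satisfies the equation $Q=0$ up to errors vanishing to infinite order. Hence $P,Q,W$ and their derivatives are $O(\rho^k)$ for all $k$, uniformly in $v$.

Let $s=-\log\rho$ and $\gt=\rho^{-1}\g$. We measure tensors and derivatives in the frame $(\pr_v,\pr_s,\rho^{1/2}\pr_A)$. With $\ga_s=e^s\ga|_{\rho=0}$ we have
\[
\gt=-2\big(dv+\tfrac12ds\big)^2+\tfrac12ds^2+\ga_s+O(\rho^{1/2}),
\]
and the error bound also holds for all frame derivatives. It follows that $\nab s\cdot\nab s=2+O(\rho^{1/2})$ and $\nab^2s=\ga_s+O(\rho^{1/2})$. Null convexity is conformally invariant, and $\g(\K,\K)=-F$. This proves the second statement.

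Moreover, up to errors $O(\rho^{1/2})$,
\[
\nab^2s-\tfrac12\gt+ds^2=\big(dv+\tfrac12ds\big)^2+\tfrac34ds^2+\tfrac12\ga_s,\qquad(\nab^2s+\tfrac12\gt)(\nab s,\nab s)=1 .
\]
Both expressions remain uniformly positive if we replace $s$ by
\[
\phi=s-\eta\sqrt{1+(v-v_0)^2},
\]
with $\eta$ small and $s\geq s_0$ large. Apply Lemma \ref{lem:carleman} to $\gt$ with $b=\frac12$. The first term on the right of \eqref{carleman} controls $\nab\phi\cdot\nab f$. We obtain \eqref{carlemanfull} for $\gt$, with frame derivatives in place of $\pr$ and with $\pr_s$ in place of $N$. Multiplying \eqref{system} by $\rho$ shows that it holds with the same replacements.

The weight decays exponentially in $v$, and $(u,w)$ decays faster than any exponential in $s$. We may therefore apply the estimate to $\chi(s)(u,w)$, where $\chi=0$ for $s\leq s_0$ and $\chi=1$ for $s\geq s_0+1$. After absorption, the right side is $O(e^{2\la(s_0+1)})$. Hence $P=0$ where $\phi>s_0+1$. Since $v_0$ is arbitrary, the proposition follows.
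\end{proof}

Lemma \ref{lem:area} and Proposition \ref{prop:horizon} prove the first part of Theorem \ref{thm1}.

\section{The stationary field near infinity}\label{sec:infinity}

In this section $f=O(r^{-k})$ means $|\pr^\alpha f|\leq C_\alpha r^{-k-|\alpha|}$ for all $\alpha$, uniformly in $t\in\RR$ and $\g\in\Om$. We write $\dk=r\pr_{t,x}$.

\subsection{A canonical gauge}

\begin{lemma}\label{lem:gaugeinf}
There is $R_0$ such that each $\g\in\Om$ admits coordinates $(t',x')=(t,x)+O(r^{-\de})$ on $\{r'\geq R_0\}$ with the following properties. In these coordinates $\g=\g_m+O(r^{-1-\de})$, and $N=(1-2m/r')^{1/2}\pr_{r'}$ is a unit geodesic field. The coordinates depend continuously on $\g$, and their construction commutes with time translations and rotations.
\end{lemma}

\begin{proof}
For fixed $t$ and $\theta\in\Sp^2$, the curve $r\mapsto(t,r\theta)$, parametrized by arclength, is a geodesic of $\g_m$. Its displacement by $\xi$ is a geodesic of $\g$ if and only if $\ddot\xi=G(\xi,\dot\xi)$, where
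\[
G(0,0)=O(r^{-2-\de}),\qquad\pr_\xi G=O(r^{-3}),\qquad\pr_{\dot\xi}G=O(r^{-2}).
\]
Integrating twice from infinity gives, for $R_0$ large, a contraction in the norm $\sup(r^\de|\xi|+r^{1+\de}|\dot\xi|)$. Differentiating the integral equation in $(t,\theta)$ shows that the fixed point satisfies $\xi=O(r^{-\de})$. Here each $t$-derivative gains a factor $r^{-1}$ by (A4). We use $(t',x')\mapsto(t',x')+\xi$ as the new chart.
\end{proof}

We drop the primes until the end of the section. Let $e_a=\pr_a+O(r^{-1})$ be the orthonormal frame which is parallel along $N$. Then $N=\theta^ie_i$. Take $X=\pr_t$ and define $\La$ by $\LL e_a=0$. The frame components of $W$ are then the $t$-derivatives of those of $\R$.

Since $[X,N]=0$, we have $P(N)=\LL N=0$. Formula \eqref{comm} with $S=e_a$ and $U=N$ gives $Q(N)=0$. For $\g_m$ the tensors $P,Q,W$ vanish, and so
\begin{equation}\label{initialdecay}
P=O(r^{-2-\de}),\qquad Q=O(r^{-3-\de}),\qquad W=O(r^{-4-\de}).
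\end{equation}

We identify $W$, $P_\mu=P(\pr_\mu)$ and $Q_\mu=Q(\pr_\mu)$ with their frame components. Let $j=0$ if $\mu=t$ and $j=1$ otherwise. Use Lemma \ref{lem:equations} with $U=r\pr_r$ and $V=\pr_\mu$. Since $\R=O(r^{-3})$, we get
\begin{align}
(r\pr_r+j)P_\mu&=O(r)\,Q,\label{infP}\\
(r\pr_r+j)Q_\mu&=O(r)\,W+O(r^{-2})P,\label{infQ}\\
r^2\square_\g W&=O(r^{-1})\dk^{\leq1}W+O(r^{-2})\dk^{\leq1}Q+O(r^{-3})\dk^{\leq1}P,\label{infW}
\end{align}
where $\square_\g$ is the scalar wave operator.

\subsection{Decay to infinite order in the mean}

Fix a probability measure $\nu$ on $\Om$ which is invariant under time translations. All the functions above are \emph{covariant}, in the sense that $f(\g_s;t,x)=f(\g;t+s,x)$. For such functions $\int\pr_tf\,d\nu=0$. Define
\[
\|f\|_\la^2=\int_\Om\int_{r\geq R_0}r^{2\la-3}|f(\g;0,x)|^2\,dx\,d\nu(\g).
\]
Let $\square_0$ be the Minkowski wave operator. We need the following estimate of Rellich type.

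\begin{lemma}\label{lem:rellich}
Let $f=\pr_tf_0$, where $f_0=O(1)$ is covariant and vanishes near $r=R_0$. If $\la\in\{\frac32,\frac52,\ldots\}$, then $\|f\|_\la\leq C_\la\|r^2\square_0f\|_\la$. In particular, the left side is finite when the right side is.
\end{lemma}

\begin{proof}
Time translations act on $L^2(\nu)$ as a unitary group $e^{it\omega}$. On covariant functions, the generator $i\omega$ acts as $\pr_t$. Let $\Pi_\ep$ be the spectral projection onto $\ep\leq|\omega|\leq\ep^{-1}$.

Since $f$ is in the range of $\omega$, we have $\|\Pi_\ep f\|_\la\to\|f\|_\la$ as $\ep\to0$, by monotone convergence. Also
\[
\|\Pi_\ep f(x)\|_{L^2(\nu)}\leq\ep^{-k}\|\pr_t^kf(x)\|_{L^2(\nu)}\leq C_k(\ep r)^{-k},
\]
and similarly for derivatives. It is thus enough to prove the estimate for $\Pi_\ep f$, which decays rapidly. We may also assume that it is a spherical harmonic of degree $\ell$.

Let $s=\log r$, $z=r^\la\Pi_\ep f$, $\la'=\la-\frac12$ and $c_\ell=(\la-1-\ell)(\la+\ell)$. Note that $|c_\ell|\geq\frac34$. We compute
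\[
r^{\la+2}\square_0\Pi_\ep f=Az-2\la'\pr_sz,\qquad A=\pr_s^2+c_\ell+r^2\omega^2 .
\]
Integrating by parts in $s$,
\[
\|Az-2\la'\pr_sz\|^2=\|Az\|^2+4\la'^2\|\pr_sz\|^2+4\la'\|r\omega z\|^2 .
\]
Pairing $Az$ with $z$ gives $|c_\ell|\|z\|^2\leq\|Az\|\|z\|+\|\pr_sz\|^2+\|r\omega z\|^2$. The lemma follows.
\end{proof}

\begin{lemma}\label{lem:rapid}
For all $\la$ and $\alpha$,
\begin{equation}\label{rapid}
\|\pr^\alpha W\|_{\la+|\alpha|}+\|\pr^\alpha Q\|_{\la-1+|\alpha|}+\|\pr^\alpha P\|_{\la-2+|\alpha|}<\infty .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{initialdecay} this holds for $\la=\frac72$. Assume it for some half-integer $\la\geq\frac72$ and all $\alpha$. Let $\chi(r)$ vanish near $R_0$ and equal $1$ for large $r$. We have $r^2(\square_\g-\square_0)=O(r^{-1})\dk^{\leq2}$, so \eqref{infW} gives
\[
\|r^2\square_0\pr^\alpha(\chi W)\|_{\la+1+|\alpha|}<\infty .
\]
Since $W$ is a time derivative, Lemma \ref{lem:rellich} gives the bound on $W$ in \eqref{rapid} with $\la+1$ in place of $\la$.

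Commuting \eqref{infQ} and \eqref{infP} with $\pr^\alpha$ increases $j$ by at most $|\alpha|$. By \eqref{initialdecay}, the commuted equations can be integrated from infinity without boundary terms. Hardy's inequality then improves by one the weight on $Q$, and after that the weight on $P$. This proves \eqref{rapid} for $\la+1$.
\end{proof}

\subsection{Unique continuation from infinity}

\begin{proposition}\label{prop:infinity}
There is $R_1$ with the following properties. Let $\Om_\infty$ be the set of $\g\in\Om$ for which $\T=\pr_t$ is Killing on $\{r\geq R_1/2\}$. Then $\Om_\infty$ is closed and translation invariant, and $\nu(\Om_\infty)=1$ for every invariant probability measure $\nu$. Moreover, in $\{r\geq R_1/2\}$ we have $\D^2r(Y,Y)>0$ for all null $Y\neq0$ tangent to the level sets of $r$.
\end{proposition}

\begin{proof}
Closedness and invariance follow from Lemma \ref{lem:gaugeinf}. Let $s=\log r$ and $\gt=r^{-2}\g$, and measure tensors in the frame $\dk$. Then
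\[
\gt=-r^{-2}dt^2+ds^2+d\theta^2+O(r^{-1}),\qquad\nab^2s=r^{-2}dt^2+O(r^{-1}),
\]
where $d\theta^2$ is the round metric. This proves the convexity statement.

Take $\phi=s+4r^{-1/2}$ and $b=-\frac12r^{-1/2}$. Up to errors $O(r^{-1})$,
\begin{align*}
\nab^2\phi-b\gt&=\big(1-\tfrac52r^{-1/2}\big)r^{-2}dt^2+\tfrac32r^{-1/2}ds^2+\tfrac12r^{-1/2}d\theta^2,\\
(\nab^2\phi+b\gt)(\nab\phi,\nab\phi)&=\tfrac12r^{-1/2}.
\end{align*}
The functions $b^2$, $\square b$ and $\square\square\phi$ are $O(r^{-1/2})$.

The proof of Lemma \ref{lem:carleman} only uses that divergences integrate to zero. It therefore applies to covariant functions, with integration in $t$ replaced by integration with respect to $\nu$. Write $[f]=\|r^{-1/4}e^{\la\phi}f\|$, where $\|\cdot\|$ is the resulting $L^2$ norm. For $u,w$ supported in $\{s\geq s_0\}$ and $\la$ large we obtain
\begin{equation}\label{carlemaninf}
\la^3[u]^2+\la[\dk u]^2+\la^2[w]^2\les[r^{1/4}\square_{\gt}u]^2+[\pr_sw]^2 .
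\end{equation}
Here $s_0$ is large and does not depend on $\nu$.

Now set $u=rW$ and $w=(r^{-1}\dk^{\leq1}P,\ \dk^{\leq1}Q)$. The scalar curvature of $\gt$ is $O(r^{-1})$, so $\square_{\gt}u=r^3\square_\g W+O(r^{-1})u$. Equations \eqref{infP}--\eqref{infW} become
\[
r|\square_{\gt}u|+|\pr_sw|\les|u|+|\dk u|+|w| .
\]
By Lemma \ref{lem:rapid} we may apply \eqref{carlemaninf} to $\chi(s)(u,w)$, where $\chi=0$ for $s\leq s_0$ and $\chi=1$ for $s\geq s_0+1$. Absorbing the right side and letting $\la\to\infty$, we find $P=0$ on $\{t=0,\ s>s_0+1\}$ for $\nu$-almost every $\g$. By invariance of $\nu$ and continuity, the same holds for all $t$.
\end{proof}

\begin{proof}[Proof of the second part of Theorem \ref{thm1}]
Extend the original metric to $t<0$ as a bounded tensor. Its translates then lie in a compact metrizable subset of $C^\infty_{loc}(\RR\times E)$. Every weak limit, as $S\to\infty$, of the measures $S^{-1}\int_0^S\de_{\g_s}\,ds$ is an invariant probability measure on $\Om$. By Proposition \ref{prop:infinity},
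\[
\frac1S\int_0^S\operatorname{dist}(\g_s,\Om_\infty)\,ds\longrightarrow0 .
\]
Hence $\operatorname{dist}(\g_s,\Om_\infty)\to0$ along a set $\TT$ of density one. All limits along $\TT$ belong to $\Om_\infty$.
\end{proof}

\section{Extension up to the photon spheres}\label{sec:sweep}

We now assume (A1)--(A5), fix $\g\in\Om_\infty$, and return to the original coordinates. Set
\[
U_0^-=\{\rho<\rho_1\},\qquad U_0^+=\{r'>R_1\}.
\]
We may assume that these regions are separated by a shell. The aim of this section is the following result.

\begin{proposition}\label{prop:sweep}
There are disjoint open sets $U^\pm\supset U_0^\pm$, each bounded by a photon sphere $S^\pm$, with the following property. The fields $\K$ and $\T$ extend smoothly to the closures of $U^-$ and $U^+$ respectively, as Killing fields which commute with $\Z$ and are tangent to $S^-$ and $S^+$. On these photon spheres, their span with $\Z$ contains timelike vectors.
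\end{proposition}

We treat both cases at once. Thus $(X,U_0)$ stands for $(\K,U_0^-)$ or $(\T,U_0^+)$, and $U_0'$ is the other region. Let $S_0$ be the tube which bounds $U_0$. The side of a tube facing $U_0$ is called its \emph{known side}.

\subsection{The optical metric}

On $\NN=\{x^2=0\}$, which is the product of $\RR$ with a planar annulus, define
\[
\gb_{ab}=\g_{ab}-\frac{\g_{a2}\,\g_{b2}}{\g_{22}},\qquad a,b\in\{t,1,3\}.
\]
This is a smooth Lorentzian metric. It satisfies (A1) and is invariant under the reflection $x^1\mapsto-x^1$. Since $\Z=x^1\pr_2$ on $\NN$, each half of $(\NN,\gb)$ is the orbit space of $\Z$ with its quotient metric.

It follows that the null geodesics of $\gb$ are the projections of the polar null geodesics, continued across the axis. Causal curves project to causal curves. So (A3) holds in each half of $\NN$, and hence in $\NN$, by passing through the axis. We identify $\Z$-invariant sets with their traces on $\NN$.

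A Killing field $X$ commuting with $\Z$ projects to a Killing field of $\gb$, which we also denote by $X$. Consider a connected invariant region between two tubes, on which $V^2:=-\gb(X,X)$ is positive. By Papapetrou's theorem (see \cite[Section 7.1]{Wald}), the twist scalars of $X$ and $\Z$ are constant, and they vanish on the axis. Hence $X$ is hypersurface orthogonal for $\gb$, and the form $-V^{-2}\gb(X,\cdot)$ is closed. Its period around the annulus vanishes by the reflection symmetry, so it equals $d\tau$ for some function $\tau$. Thus
\begin{equation}\label{optical}
\gb=V^2(-d\tau^2+h),\qquad X=\pr_\tau .
\end{equation}
Here $h$, the \emph{optical metric}, is a Riemannian metric on the space of orbits, which we identify with the slice $\{t=0\}$. It is given algebraically in terms of $\gb$ and $X$. Null geodesics of $\gb$ project to geodesics of $h$. As for any static metric,
\begin{equation}\label{gradV}
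|d\log V|_h^2=\gb^{-1}(dV,dV)=-\tfrac12\,\overline\D_aX_b\,\overline\D{}^aX^b .
\end{equation}

An $X$-invariant tube corresponds to a reflection symmetric closed curve $\Ga$ in the slice. We call $\Ga$ \emph{convex} if its $h$-curvature vector is nowhere zero and points away from the known side. Equivalently, each null geodesic of $\gb$ tangent to the tube bends strictly into the known side. By Propositions \ref{prop:horizon} and \ref{prop:infinity}, the region $\overline{U_0}\setminus\HH$ is foliated by tubes with this property.

\subsection{Sweeps}

\begin{definition}
A \emph{sweep} of duration $\si_*\in(0,\infty]$ is an extension of $X$, as a Killing field commuting with $\Z$, to an open set
\[
U=U_0\cup\bigcup_{0\leq\si<\si_*}S_\si
\]
such that the following hold.
\begin{enumerate}
\item The $S_\si$ are $X$-invariant tubes. For each $\si$, they foliate the closed region $A_\si$ between $S_0$ and $S_\si$. On $A_\si$ the field $X$ is bounded and $V$ is bounded below, with constants which may depend on $\si$.
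\item The corresponding curves $\Ga_\si$ are convex and move by the curve shortening flow of $h$.
\end{enumerate}
\end{definition}

Sweeps of short duration exist, because $X$ is known slightly beyond $S_0$. We fix a maximal sweep. The $h$-length of $\Ga_\si$ is at most the length $\ell_0$ of $\Ga_0$. The next three lemmas give estimates which do not depend on $\si$.

\begin{lemma}\label{lem:escape}
A null geodesic of $\gb$ which is tangent to some $S_\si$, or crosses it towards the known side, stays in $U$ from then on. It eventually enters $U_0$ and does not leave it. This holds for either orientation of the geodesic. Consequently the sets $U^-$ and $U^+$ of any two sweeps from the two ends are disjoint, and all tubes $S_\si$ lie in a fixed shell.
\end{lemma}

\begin{proof}
The set $U\setminus\HH$ is foliated by convex tubes. A geodesic moving towards the known side can therefore never turn back. On the compact annulus between $\Ga_0$ and $\Ga_\si$, the function $e^{-C\si}$ is strictly $h$-convex for large $C$. So the geodesic leaves this annulus after a finite length. This proves the first statement.

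Each point of $U^+$ lies on a null geodesic tangent to a leaf of the foliation of $U^+$. This geodesic ends up in $U_0^+$ in both directions. On the other hand, every null geodesic through a point of $U^-\setminus\HH$ ends up in $U_0^-$ in at least one direction. Hence $U^+\cap U^-=\emptyset$. In particular $U$ does not meet $U_0'$.
\end{proof}

\begin{lemma}\label{lem:bounds}
On $U\setminus U_0$ the field $X$ is bounded and $V\geq c$.
\end{lemma}

\begin{proof}
On $S_0$ we have $c\leq Xt\leq C$, the form $d\tau$ is bounded, and the $t$-sections have bounded diameter. So for $a,b\in S_0$, each of $|t(a)-t(b)|$ and $|\tau(a)-\tau(b)|$ is bounded in terms of the other.

Let $d$ be the $h$-distance between $\Ga_0$ and $\Ga_\si$. We first show that $d\leq C$. By (A3) there is a future causal curve which starts on $S_0$, meets $S_\si$, and returns to $S_0$, all within a time interval of bounded length. It contains an arc in $A_\si$ from some $a\in S_0$ to some $p\in S_\si$. Later it contains an arc in $A_\si$ from some $q\in S_\si$ to some $b\in S_0$. By \eqref{optical},
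\[
\tau(p)-\tau(a)\geq d,\qquad\tau(b)-\tau(q)\geq d .
\]
We also have $\tau(q)\geq\tau(p)-\ell_0$. Otherwise there would be a future timelike curve in $S_\si$ from $q$ to $p$, although $t(p)\leq t(q)$. Adding the three inequalities gives
\[
2d\leq\tau(b)-\tau(a)+\ell_0\leq C .
\]

Thus each point of $\Ga_\si$ is joined to $\Ga_0$ by a path of $h$-length at most $C$. Let $p\in S_\si$. Lifting such a path, we obtain null curves in $A_\si$ from some $a\in S_0$ to $p$, and from $p$ to some $b\in S_0$, with $\tau(b)-\tau(a)\leq2C$. Then $t(b)-t(a)$ is bounded, so by (A1) these curves have bounded Euclidean length. By Remark \ref{rem:transport}, $X$ and its derivatives are bounded at $p$, uniformly in $p$ and $\si$.

Now \eqref{gradV} shows that $|d\log V|_h\leq C$. Integrating along the same paths gives $V\geq c$.
\end{proof}

\begin{lemma}\label{lem:lipschitz}
In $\NN$, the set $U$ is a Lipschitz domain, with uniform constants.
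\end{lemma}

\begin{proof}
Fix a leaf $S'$ of the convex foliation of $U_0'$. Let $p\in S_\si$. By (A3), $J^+(p)$ meets $S'$ within a bounded time. Consider a point of $J^+(p)\cap S'$ at which $t$ is least. It does not lie in $I^+(p)$, so it is joined to $p$ by a null geodesic. This geodesic stays at a definite distance from $\HH$. If $S'\subset U_0^-$, this is because it does not cross $S'$. If $S'\subset U_0^+$, it is because a geodesic entering $U_0^-$ cannot leave. Let $Y$ be its initial direction.

Solutions of the geodesic equation depend continuously on their data, uniformly on bounded time intervals. So there is $\eta>0$, independent of $p$ and $\si$, with the following property: every future null geodesic which starts within $\eta$ of $p$, with direction within $\eta$ of $Y$, reaches $U_0'$. If such a geodesic starts at $q\in S_\si$, then by Lemma \ref{lem:escape} it points strictly away from the known side.

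The tubes are uniformly timelike by Lemma \ref{lem:bounds}. We have just seen that the null directions at $q$ which point away from the known side include an arc of definite size around $Y$. It follows that the constant vector $Y$ is uniformly transversal to $S_\si$, and points away from the known side, at all points of $S_\si$ in a ball of uniform radius around $p$.

A line parallel to $Y$ therefore meets $S_\si$ at most once in this ball. So near $p$, the known side of $S_\si$ is the subgraph of a uniformly Lipschitz function. The same is true of $U$, which is the increasing union of these known sides.
\end{proof}

\subsection{Proof of Proposition \ref{prop:sweep}}

We use Grayson's theorem \cite{Grayson} in the following form. On a closed smooth Riemannian surface, the curve shortening flow of a smooth embedded non-contractible curve exists and stays embedded for all time, and its curvature tends to zero in $C^\infty$.

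\emph{The final curve.} By Lemmas \ref{lem:bounds} and \ref{lem:lipschitz} and the extension theorem for Lipschitz domains \cite[Chapter VI]{Stein}, $X$ extends to a smooth vectorfield near $\overline U$, not necessarily Killing. Hence $h$ extends to a smooth metric near the closure of the annulus swept by the curves $\Ga_\si$. Extend it further, in any way, to a torus in which $\Ga_0$ is not contractible. Then $\Ga_\si$ is a curve shortening flow on this torus, and Grayson's theorem applies.

The curvature $k$ satisfies $\pr_\si k=k''+(k^2+K_h)k$, where $K_h$ is the Gauss curvature. So it stays positive. If $\si_*<\infty$, the curves $\Ga_\si$ therefore converge as $\si\to\si_*$ to a smooth, embedded, convex curve $\Ga_*$.

If $\si_*=\infty$, the curves move monotonically, have bounded length, and have curvature tending to zero. They therefore converge smoothly to a closed geodesic $\Ga_*$. As a limit of embedded curves, $\Ga_*$ has no transversal self-intersection. It is not multiply covered, because its homotopy class is primitive. So it is embedded.

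\emph{The final tube.} The flow of $X$ preserves $U$, and hence $\pr U$. By Lemma \ref{lem:bounds} we have $c\leq Xt\leq C$ on $\overline U\setminus U_0$. Thus in both cases $S_*:=\pr U$ is the union of the orbits through $\Ga_*$.

The flow also preserves the Riemannian metric $V^2(d\tau^2+h)$, which is bounded and uniformly positive. The derivatives of the flow are therefore bounded uniformly in time. Together with Lemma \ref{lem:lipschitz}, this shows that $S_*$ is a smooth embedded surface with uniform bounds. It is reflection symmetric, so it crosses the axis orthogonally and generates a smooth tube in spacetime. The signed Euclidean distance $\psi$ to this tube, taken positive on the known side, is bounded on a neighborhood of uniform size. The field $X$ is smooth up to the tube and tangent to it.

\emph{The duration is infinite.} Suppose that $\si_*<\infty$. Convexity of $\Ga_*$ gives \eqref{convex} at $t=0$, and then on all of $S_*$ by invariance under the flow. By Proposition \ref{prop:extension}, $X$ extends as a Killing field to a neighborhood of $S_*$ of uniform size. We may assume $V\geq c/2$ there.

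The flow preserves the distance to $S_*$ in the metric $V^2(d\tau^2+h)$. So orbits which start close to $\Ga_*$ are complete and stay in this neighborhood. The true optical metric is thus defined on both sides of $\Ga_*$, and the curve shortening flow can be continued for a short time. This contradicts maximality.

Hence $\si_*=\infty$ and $\Ga_*$ is a geodesic. By \eqref{optical}, the null curves of $S_*$ are null geodesics of $\gb$. So $S_*$ is a photon sphere. The sets $U^\pm$ are disjoint by Lemma \ref{lem:escape}. This proves Proposition \ref{prop:sweep}. \qed

\section{Proof of the main theorem}\label{sec:proofs}

\subsection{Matching the Killing fields}

\begin{lemma}\label{lem:match}
If $S^-\cap S^+\neq\emptyset$, then $\T$ extends to a Killing field on $\RR\times E$ which commutes with $\Z$ and is tangent to $\HH$.
\end{lemma}

\begin{proof}
We work first in $\NN$. The surfaces $S^\pm$ bound disjoint regions, so they are tangent at each common point. Both then contain the two null geodesics tangent to them at that point. Any two points of $S^+$ are joined by a broken null curve in $S^+$, and likewise for $S^-$. Hence $S^-=S^+=:S$.

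The projections of $\K$ and $\T$ are nonvanishing Killing fields of the two dimensional surface $S$. Both annihilate the function $\g(\Z,\Z)$, whose differential on $S$ is nonzero at points close to the axis but not on it. So they are proportional on an open set. Proportional Killing fields have a locally constant ratio, say $\alpha\neq0$.

In spacetime, $\K-\alpha\T$ is then a Killing field of the tube $S$ which is proportional to $\Z$ on an open set. Therefore $Y=\K-\alpha\T-\beta\Z$ vanishes on an open subset of $S$, for some constant $\beta$.

Along $S$ define $\D Y=\D\K-\alpha\D\T-\beta\D\Z$, using one-sided derivatives. On the open subset, this skew form vanishes on a hyperplane, so it is zero. By Remark \ref{rem:transport}, $(Y,\D Y)$ vanishes on all of $S$, and the fields $\T$ and $\alpha^{-1}(\K-\beta\Z)$ agree to infinite order on $S$. The second field is the required extension.
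\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

We use the uniqueness theorem of Carter and Robinson in the form given in \cite[Sections 5--7]{CC} and \cite[Section 3]{CCH}.

\begin{quote}
Consider a smooth, stationary, axisymmetric, asymptotically flat, $I^+$-regular vacuum spacetime with a connected non-degenerate event horizon. Its domain of outer communications is isometric to a subextremal Kerr exterior.
\end{quote}

Here $I^+$-regular means three things. The stationary field is complete. The domain of outer communications is globally hyperbolic. Finally, it contains a connected acausal spacelike hypersurface whose closure is the union of a compact set and asymptotically flat ends, and whose boundary is a cross-section of the future event horizon. The analyticity assumed in the main theorem of \cite{CC} is not needed once the axial field is given. Only the metric on the closure of the domain of outer communications enters.

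Let $\g\in\Om_\infty$, and recall that $\Om_\infty$ contains all limits along $\TT$. If the photon spheres of Proposition \ref{prop:sweep} are disjoint, (b) holds. Otherwise Lemma \ref{lem:match} applies, and we check the hypotheses above.
\begin{itemize}
\item The field $\T$ is bounded by Remark \ref{rem:transport}, and it is tangent to $\HH$. So it is complete.
\item By (A2) and (A3), the domain of outer communications is $\{r>1\}$, and its future horizon is $\HH$. This horizon is connected, and it is non-degenerate by Proposition \ref{prop:horizon}.
\item The function $t$ is a time function, causal curves have bounded speed, and a future causal curve which reaches $\HH$ cannot return to $\{r>1\}$. So causal diamonds in $\{r>1\}$ are compact, and this region is globally hyperbolic.
\item The slice $\{t=0\}$ is acausal, is asymptotically flat by (A4), and meets each generator of $\HH$ once.
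\end{itemize}
Thus $\{r>1\}$ is a subextremal Kerr exterior. Its mass is $m$ by (A4), and its horizon has area $A_\infty$ by Lemma \ref{lem:area}. This is (a). The two alternatives exclude each other, since Kerr has only one photon sphere. \qed

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor1}]
Suppose that a limit of $\g_{s_n}$ has two disjoint photon spheres. At time $0$ they meet the positive axis at two distinct points. A null geodesic tangent to a photon sphere at a point of the axis is polar, so it stays in that photon sphere for all time. For large $n$, nearby null geodesics of $\g_{s_n}$ through the two points stay in a fixed shell during an arbitrarily long time interval. This contradicts (A6). Hence every element of $\Om_\infty$ is $Kerr(a,m)$.

Now let $\g'$ be any limit. The closure of its set of translates carries an invariant probability measure, so it contains some $\g''\in\Om_\infty$. Consider translates of $\g'$ which converge to $\g''$. After shifting $v$ by constants, the coordinates of Lemma \ref{lem:gaussian} for $\g'$ converge along a subsequence to coordinates for $\g''$. The coefficients in \eqref{gaussian} do not depend on $v$ for $\rho\leq\rho_1$, so they are the same for $\g'$ and $\g''$. Thus $\g'$ is isometric to $Kerr(a,m)$ near the horizon.
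\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
For a periodic metric, $\Om$ consists of the translates of $\g$. One of them is a limit along $\TT$, and Theorem \ref{thm2} applies to it.
\end{proof}

\end{document}
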